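\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{datastructure}{Data Structure}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}[1]{\medskip\noindent{\large\tt #1}~\hrulefill\par\nopagebreak\smallskip\noindent}

\begin{document}

\title{\Large\bf Maintaining Exact Inverses \\ for Deterministic Fully Dynamic Transitive Closure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we give a deterministic algorithm for fully dynamic
transitive closure on general directed graphs with $O(n^{1.536})$
worst-case time per edge update and per query. The best previous
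deterministic bound was $O(n^{1.969})$.

The known fast algorithms count paths modulo a random prime, or with
random weights, because exact counts are too long. We show that exact
arithmetic is affordable. For an integer matrix with polynomially bounded
entries and inverse, we maintain the determinant and the Smith form, and
report any entry of the inverse as an exact fraction, with $O(n^{1.536})$
\emph{bit} operations per entry update or query. Over polynomials, the
same algorithm maintains the characteristic polynomial and the Frobenius
form of an arbitrary matrix over an arbitrary field, deterministically and
with the same exponent. A subquadratic bound for this problem was known
only with randomization and for matrices with a single invariant factor.
\end{abstract}

\section{Introduction}

This paper studies how fast reachability can be maintained in a changing
directed graph without random bits. In the \emph{fully dynamic transitive
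closure problem}, edges of an $n$-vertex digraph are inserted and deleted
one at a time, and a query asks whether a given vertex currently reaches
another. Searching the graph costs $O(n^2)$ per query. Keeping all the
answers in a table costs $\Omega(n^2)$ for some updates. The goal is to
make both kinds of operation much cheaper than $n^2$.

\paragraph{Previous Work.}
Demetrescu and Italiano~\cite{DI} were the first to achieve this, with
$O(n^{1.58})$ time per update and $O(n^{0.58})$ per query on acyclic
graphs. Like King and Sagert~\cite{KS99}, they count paths. Their
algorithm is deterministic if $n$-bit numbers can be multiplied at unit
cost. With words of logarithmic size it counts modulo a random prime, and
it may err. Sankowski~\cite{S04} extended the approach to general digraphs
by maintaining the inverse of a random matrix. Van den Brand, Nanongkai
and Saranurak~\cite{BNS19} reached $O(n^{1.407})$ for both operations,
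again with randomization, and asked for a deterministic subquadratic
algorithm. Van den Brand and Karczmarz~\cite{BK23} gave one, which also
computes single-source distances. It takes $O(n^{1.969})$ time per
operation, and would take $\Ot(n^{2-1/30})$ if matrices could be
multiplied in quadratic time. To our knowledge this is the best
deterministic bound, even for acyclic graphs.

A related line of work maintains the Frobenius form of a matrix over a
field. Frandsen and Sankowski~\cite{FS11} gave a randomized algorithm with
$\Ot(kn^2)$ time per rank-one update for matrices with $k$ invariant
factors, and asked whether entry updates can take subquadratic time.
Karczmarz and Sankowski~\cite{KS23} applied Frobenius forms to dynamic
distances. The work closest to ours is by van den Brand, Karczmarz and
Patel~\cite{BKP26}. They maintain the Frobenius form, and hence unweighted
distances, in time
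\begin{equation}\label{eq:bound}
\Ot\bigl(nd+\MM(n,d,d)\cdot n/d^2\bigr)
\end{equation}
per entry update. Here $d$ is a parameter and $\MM(n,d,d)$ is the cost of
multiplying an $n\times d$ by a $d\times d$ matrix. Their algorithm is
Monte Carlo, works over a large finite field, and requires the matrix to
have a single invariant factor at all times. They leave general matrices
open. For graphs, random weights enforce that requirement and also prevent
paths from canceling.

\paragraph{Our Results.}
We solve fully dynamic transitive closure on general digraphs
\emph{deterministically} in $O(n^{1.536})$ worst-case time per update and
per query (Theorem~\ref{th:tc}). The data structure also detects cycles.
At the cost of a factor $1/\epsilon$ it reports $(1+\epsilon)$-approximate
distances.

This follows from an algorithm that maintains an \emph{exact} inverse, over
the integers or over polynomials, within the bound~(\ref{eq:bound})
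(Theorem~\ref{th:main}). Over the integers the bound counts bit
operations, although each entry of the inverse may have $\Omega(n)$ bits.
The algorithm is deterministic and allows any number of invariant factors.
It therefore also answers the question of~\cite{FS11} for all matrices
over all fields (Theorem~\ref{th:charpoly}). Combined with the usual
randomized encodings, it maintains exact distances with negative weights,
and the weight of a maximum weight matching in a general graph, in
$O(Wn^{1.536})$ time for integer weights bounded by $W$
(Theorem~\ref{th:weighted}).

The exponent $1.536$ uses the recent bounds on rectangular matrix
multiplication~\cite{OAI26,U26,ABZ26}, while the exponents quoted above
are those of the original papers. With the earlier multiplication bounds,
(\ref{eq:bound}) is $O(n^{1.58})$~\cite{BKP26}, so our improvement
over~\cite{BK23} does not depend on this progress. We do not match the
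fastest randomized reachability algorithm~\cite{BNS19}, or the sublinear
query time of~\cite{DI}.

Several ingredients are borrowed. Our representation of the inverse is the
\emph{outer product adjoint formula} of Storjohann~\cite{St15}; see also
Birmpilis, Labahn and Storjohann~\cite{BLS}, who use the splitting of long
integers into short pieces that appears in Lemma~\ref{le:forms}. Logging
updates and applying them by rectangular products goes back to~\cite{DI}.
Our contribution is a way to update this representation by a program that
only combines adjacent coordinates, together with a way to run many such
programs on all rows at once.

Section~\ref{se:defs} defines the problems and Section~\ref{se:overview}
outlines the method. Section~\ref{se:matrices} develops the algebraic
tools, and Section~\ref{se:main} gives the data structure and the result on
transitive closure. Section~\ref{se:more} contains the other applications,
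and Section~\ref{se:concl} some open problems.

\section{Fully Dynamic Transitive Closure}\label{se:defs}

\begin{definition}
The {\sc Fully Dynamic Transitive Closure Problem} is to maintain a
digraph $G$ on $\{1,\dots,n\}$, $n\ge2$, initially without edges, under the
following operations.
\begin{itemize}
\item {\tt Insert}$(x,y)$ and {\tt Delete}$(x,y)$: add or remove the edge $(x,y)$.
\item {\tt Query}$(x,y)$: decide whether $G$ has a path from $x$ to $y$.
\end{itemize}
\end{definition}

We reduce this to a problem on matrices. Let $R$ be either $\Z$ or $\F[z]$
for a field $\F$, and let $Q$ be its field of fractions. For $R=\Z$, let
$|\xi|$ be the usual absolute value and $\beta=2$. For $R=\F[z]$, let
$|\xi|=2^{\deg\xi}$ and $\beta=z$. A \emph{digit} is a bit or a
coefficient. \emph{Rounding} $\xi\in Q$ means taking its nearest integer
or its polynomial part; the remainder has absolute value at most $1/2$.

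We call $\xi\in Q$ \emph{small} if $|\xi|\le1/4$ (for $\Z$) or
$\deg\xi<0$ (for $\F[z]$). A small element is determined by its class in
$Q/R$. An approximation of the class with error less than $1/4$ gives an
approximation of the element with the same error.

\begin{definition}\label{def:inverse}
Fix an integer $1\le\ell\le n^{O(1)}$. A matrix $B\in R^{n\times n}$ is
{\sc Admissible} if its entries have absolute value at most $2^\ell$, it
is nonsingular, and all entries of $M=B^{-1}$ are small. The {\sc Exact
Dynamic Inverse Problem} is to maintain a matrix $B$, promised to be
admissible at all times, under the following operations.
\begin{itemize}
\item {\tt Init}$(q)$: set $B\leftarrow qI$, where $q\in R$.
\item {\tt Update}$(a,b,t)$: set $B[a,b]\leftarrow B[a,b]+t$, and return
$\det B$ and the invariant factors (the Smith form) of $B$.
\item {\tt Lookup}$(x,y)$: return $M[x,y]$ as an exact fraction.
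\end{itemize}
\end{definition}

\begin{lemma}\label{le:reduction}
Let $A$ be the adjacency matrix of $G$, let $q\ge4n$ be an integer, and let
$B=qI-A$. Then $M=B^{-1}$ exists and its entries are small. If $x$ does not
reach $y$, then $M[x,y]=0$. If the distance from $x$ to $y$ is $k$, then
$q^{-k-1}\le M[x,y]\le2n^kq^{-k-1}$.
\end{lemma}

\begin{proof}
The entry $A^j[x,y]\le n^j$ counts the walks of length $j$ from $x$ to $y$.
So $M=\sum_{j\ge0}A^jq^{-j-1}$ converges, and the bounds follow by summing
a geometric series. All entries are at most $2/q\le1/4$.
\end{proof}

Time is measured in bit operations for $\Z$, and in field operations and
zero tests for $\F[z]$. Logarithms are binary, and $\Ot$ hides factors
polylogarithmic in $n$. Multiplication, division and extended gcd of
$\lambda$-digit elements take $\Ot(\lambda)$ deterministic time~\cite{GG}.
Throughout,
\[
L=3n(\ell+\lceil\log n\rceil),
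\]
so that every admissible matrix has $|\det B|\le2^{L/3}$.

We let $\MM(n,d,d)\ge nd$ be such that an $n\times d$ and a $d\times d$
matrix with $\lambda$-digit entries can be multiplied in
$\Ot(\MM(n,d,d)\,\lambda)$ time. Let $\omega(a,b,c)$ be the exponent of
multiplying an $n^a\times n^b$ by an $n^b\times n^c$ matrix. For
$d=\lceil n^\delta\rceil$, recursion on a fixed bilinear algorithm gives
$\MM(n,d,d)=O(n^{\omega(1,\delta,\delta)+\gamma})$ for any fixed
$\gamma>0$. Over every field, $\omega(1,k,1)\le1+k+1/(4k)$ for
$k\ge1/2$~\cite{ABZ26}, following~\cite{OAI26,U26}. By symmetry and
scaling,
\begin{equation}\label{eq:omega}
\omega(1,\delta,\delta)=\delta\cdot\omega(1,1/\delta,1)\le1+\delta+\delta^2/4
\qquad(0<\delta\le1).
\end{equation}

\section{Overview of Our Approach}\label{se:overview}

Lemma~\ref{le:reduction} needs no randomness, because a sum of positive
numbers cannot vanish. The difficulty is that $M$ has $n^2$ entries of
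about $n$ digits each. Modulo $R$, however, $M$ describes a bilinear
pairing on the module $R^n/BR^n$, and an element of this module has only
about $n$ digits. So we store one \emph{label} of that length for each row
and each column, and we recover an entry by pairing two labels.

A label has one coordinate for each invariant factor of $B$. A
deterministic algorithm has no control over these factors: there may be one
huge factor, $n$ tiny ones, or anything between, and an update may change
all of them. We show that an update nevertheless acts on labels in a simple
way. One coordinate is added in front, and then a constant number of sweeps
combine adjacent coordinates. The sweeps are computed from just two labels
in $\Ot(n)$ time. We log them, and when a label is needed we replay the log
on it. With $d$ logged updates this costs $\Ot(nd)$.

To empty the log we must replay it on all $2n$ labels, and doing so one
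label at a time would cost $n^2$ per update. Instead we treat the replay as
a linear map and use fast matrix multiplication. The first $O(d)$
coordinates may be long, but they split into $O(d)$ pieces of about $n/d$
digits, and each piece can be computed from approximations of that length.
The remaining coordinates are short, but they may be many. Since the sweeps
are local, only $O(d)$ values ever pass through any one coordinate. Once we
know these values, the two sides of that coordinate become independent, and
we can divide and conquer.

\section{Dynamic Matrices}\label{se:matrices}

\subsection{Labels for the Inverse}

\begin{definition}
A {\sc Chain} is a sequence $S=(s_1,s_2,\dots)$ of nonzero elements of $R$,
called moduli, almost all equal to $1$, such that $s_{i+1}\mid s_i$ and
$\vol(S)=\prod_is_i$ has absolute value at most $2^L$. We let
$\Lambda(S)$ be the $R$-module of sequences $u=(u_1,u_2,\dots)$ over $Q/R$
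with $s_iu_i=0$ for all $i$. For $u,v\in\Lambda(S)$ we put
\[
\ip uv_S=\sum_is_iu_iv_i\ \in Q/R .
\]
\end{definition}

The sum is computed with arbitrary representatives in $Q$. The choice does
not matter, because $s_iu_i$ and $s_iv_i$ are then in $R$. The pairing is
symmetric and bilinear. Coordinates with a unit modulus are zero and are
not stored. At most $L$ coordinates remain, an element of $\Lambda(S)$ has
$O(L)$ digits, and
\begin{equation}\label{eq:decay}
|s_i|\le2^{L/i}.
\end{equation}
A pairing is evaluated in $\Ot(L)$ time by summing from the last coordinate
to the first, since the sum of the terms from position $i$ on has
denominator $s_i$. The \emph{order} of $g\in\Lambda(S)$ is a generator of
the ideal $\{r\in R:rg=0\}$. We write
$g^\perp=\{u\in\Lambda(S):\ip ug_S=0\}$. Statements about orders and
volumes are meant up to units.

\begin{definition}
A {\sc Labeling} of an admissible matrix $B$ consists of a chain $S$ with
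$\vol(S)=\det B$, row labels $u^1,\dots,u^n\in\Lambda(S)$ and column labels
$v^1,\dots,v^n\in\Lambda(S)$, such that
$\ip{u^x}{v^y}_S\equiv B^{-1}[x,y]\pmod R$ for all $x,y$.
\end{definition}

Since the entries of $B^{-1}$ are small, two labels determine an entry
exactly.

\begin{lemma}\label{le:smith}
In any labeling of $B$, the non-unit moduli are the non-unit invariant
factors of $B$.
\end{lemma}

\begin{proof}
Map $\kappa\in R^n$ to $\sum_y\kappa_yv^y\in\Lambda(S)$. If the image is
zero, pairing it with each $u^x$ shows that $B^{-1}\kappa\in R^n$. So the
kernel lies in $BR^n$, and $R^n/BR^n$ is a quotient of a submodule of
$\Lambda(S)$. Both $R^n/BR^n$ and $\Lambda(S)$ have $|\det B|$ elements if
$R=\Z$, and dimension $\deg\det B$ if $R=\F[z]$. Hence they are isomorphic.
\end{proof}

\subsection{Shrinking Labels by Local Programs}

\begin{definition}
A {\sc Local Program} over a chain $S$ acts on registers
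$w_1,w_2,\ldots\in Q/R$. It is a sequence of instructions
$w_i\leftarrow cw_i+c'w_j$, where $|i-j|=1$ and $c,c'\in R$ have
$O(\log|s_{\min(i,j)}|)$ digits. Each register is written $O(1)$ times, and
registers with a unit modulus are never written. The program is {\sc Safe}
on an input if the registers hold an element of $\Lambda(S)$ throughout the
run.
\end{definition}

A local program computes an $R$-linear map, and a safe run takes $\Ot(L)$
time. To build such programs we use two standard gcd computations
(see~\cite{St00}).

\begin{lemma}\label{le:gcd}
Let $f,g,s\in R$, $s\ne0$, have at most $\lambda$ digits. In
$\Ot(\lambda)$ time we can find:
\begin{enumerate}
\item[(a)] a divisor $c$ of $s$ with $\gcd(f+cg,s)=\gcd(f,g,s)$;
\item[(b)] an element $c$, invertible modulo $s$, with
$cf\equiv\gcd(f,s)\pmod s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Dividing by the gcd, assume $\gcd(f,g,s)=1$. Let
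$c=s/\gcd(f^\lambda\bmod s,\,s)$, the largest divisor of $s$ coprime to
$f$. Every prime factor of $s$ divides exactly one of $f$ and $cg$, and so
does not divide their sum.

(b) Let $e=\gcd(f,s)$, and let $c_0$ be an inverse of $f/e$ modulo $s/e$.
By (a), we can add a multiple of $s/e$ to $c_0$ to make it coprime to $s$.
\end{proof}

The next lemma is our main tool. It says that if all the labels on one side
are orthogonal to a known element, then the labels on both sides can be
shortened.

\begin{lemma}\label{le:shrink}
Given a chain $S$ and an element $g\in\Lambda(S)$ of order $o$, in $\Ot(L)$
time we can compute a chain $S'$ and local programs $\Phi,\Psi$ over $S$
such that:
\begin{enumerate}
\item[(a)] $s'_i\mid s_i$ for all $i$, and $\vol(S')=\vol(S)/o$;
\item[(b)] $\Phi$ is safe on $\Lambda(S)$ and maps it into $\Lambda(S')$;
\item[(c)] $\Psi$ is safe on $g^\perp$ and maps it injectively into $\Lambda(S')$;
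\item[(d)] $\ip{\Psi u}{\Phi v}_{S'}=\ip uv_S$ for all $u\in g^\perp$ and
$v\in\Lambda(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_k$ be the non-unit moduli and let $\rho_i=s_i/s_{i+1}$.
We first bring $g$ to a normal form. We use three kinds of moves, each of
which appends one instruction to $\Phi$ (acting on $v$) and one to $\Psi$
(acting on $u$):
\[
\begin{array}{lll}
\text{(I)} & v_i\leftarrow v_i+cv_{i+1}, & u_{i+1}\leftarrow u_{i+1}-c\rho_iu_i;\\
\text{(II)} & v_{i+1}\leftarrow v_{i+1}+c\rho_iv_i,\quad & u_i\leftarrow u_i-cu_{i+1};\\
\text{(III)} & v_i\leftarrow cv_i, & u_i\leftarrow\bar cu_i,\quad
\text{where }c\bar c\equiv1\!\!\pmod{s_i}.
\end{array}
\]
Each instruction is an automorphism of $\Lambda(S)$, and substitution shows
that each move preserves $\ip uv_S$. We apply the instructions for $v$ to
$g$ as well. This preserves the order of $g$ and the condition
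$u\in g^\perp$.

For the current $g$, write $g_i=f_i/s_i$, $e_i=\gcd(f_i,s_i)$ and
$o_i=s_i/e_i$. Thus $o_i$ is the order of $g_i$. Move (I) adds
$c\rho_if_{i+1}$ to $f_i$, and move (II) adds $cf_i$ to $f_{i+1}$. We make
three sweeps, choosing each $c$ by Lemma~\ref{le:gcd}.
\begin{enumerate}
\item For $i=k-1,\dots,1$, use (I) to replace $e_i$ by
$\gcd(e_i,\rho_ie_{i+1})$. Afterwards $e_i\mid\rho_ie_{i+1}$ for all $i<k$,
which is equivalent to $o_{i+1}\mid o_i$.
\item For $i=1,\dots,k-1$, use (II) to replace $e_{i+1}$ by
$\gcd(e_i,e_{i+1})$. This keeps the relation $e_i\mid\rho_ie_{i+1}$, since
$e_i$ divides $\rho_i$ times each argument of the gcd. It keeps the same
relation at $i+1$, since $e_{i+1}$ is replaced by a divisor. Afterwards we
also have $e_{i+1}\mid e_i$ for all $i<k$.
\item For every $i\le k$, use (III) to make $f_i=e_i$.
\end{enumerate}
Now $s_i=e_io_i$, $e_{i+1}\mid e_i$, $o_{i+1}\mid o_i$ and $g_i=1/o_i$. In
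particular $o=o_1$. Put $o_{k+1}=1$, and define $s'_i=e_io_{i+1}$ for
$i\le k$ and $s'_i=1$ for $i>k$. Then $s_{i+1}\mid s'_i\mid s_i$, so $S'$
is a chain, and (a) holds.

We end the two programs by computing in place, for $i=1,\dots,k$,
\[
v'_i=\frac{o_i}{o_{i+1}}\,v_i-v_{i+1},
\qquad
u'_i=u_i+\frac{e_{i-1}}{e_i}\,u'_{i-1}\quad(u'_1=u_1).
\]
We have $s'_iv'_i=s_iv_i-s'_iv_{i+1}=0$, which gives (b).

For the rest, choose representatives of the $u_i$ and $v_i$ in $Q$, with
$v_{k+1}=0$, and read the last display in $Q$. Let
$P_i=\sum_{j\le i}e_ju_j$, so that $e_iu'_i=P_i$. The condition
$u\in g^\perp$ says that $P_k\in R$. Therefore
\[
s'_iu'_i=o_{i+1}P_i\equiv-\sum_{i<j\le k}o_{i+1}e_ju_j\equiv0\pmod R,
\]
because $s_j\mid o_{i+1}e_j$ for $j>i$. The map $u\mapsto u'$ is triangular
with unit diagonal, hence injective, and (c) follows. Finally, summation by
parts gives (d):
\[
\sum_{i=1}^ks'_iu'_iv'_i=\sum_{i=1}^kP_i\,(o_iv_i-o_{i+1}v_{i+1})
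=\sum_{i=1}^k(P_i-P_{i-1})\,o_iv_i=\sum_{i=1}^ks_iu_iv_i .
\]
The work on positions $i$ and $i+1$ takes $\Ot(\log|s_i|)$ time, for a
total of $\Ot(L)$.
\end{proof}

\subsection{Changing One Entry}

Let $B$ be admissible, with labeling $(S,u^x,v^y)$, and let $B'$ be an
admissible matrix obtained by adding $t$ to $B[a,b]$. Write $M,M'$ for the
inverses and $N,N'$ for the determinants. Let $S^+=(NN',s_1,s_2,\dots)$.
This is a chain, because $s_1\mid N$ and $|N^2N'|\le2^L$. Define the
following elements of $\Lambda(S^+)$:
\begin{equation}\label{eq:plus}
\hat u^x=\Bigl(-\frac{t\,M[x,a]}{N'},\ u^x\Bigr),
\qquad
\hat v^y=\Bigl(\frac{M[b,y]}{N'},\ v^y\Bigr).
\end{equation}

\begin{lemma}\label{le:step}
From $S$, $N$, $t$, $u^b$ and $v^a$ we can compute, in $\Ot(L)$ time, the
value $N'$, a chain $S'$, and local programs $\Pi_{\rm row},\Pi_{\rm col}$
over $S^+$ with the following properties. Each modulus of $S'$ divides the
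modulus of $S^+$ in the same position. The programs are safe on all
$\hat u^x$ and all $\hat v^y$, respectively. The chain $S'$ and the labels
$\Pi_{\rm row}\hat u^x$, $\Pi_{\rm col}\hat v^y$ form a labeling of $B'$.
\end{lemma}

\begin{proof}
We obtain $M[b,a]$ from $\ip{u^b}{v^a}_S$, and then $N'=N(1+tM[b,a])$. By
the Sherman--Morrison formula,
\[
\ip{\hat u^x}{\hat v^y}_{S^+}\equiv M[x,y]-\frac{t\,M[x,a]\,M[b,y]}{1+tM[b,a]}=M'[x,y]
\pmod R .
\]
So the pairings are already correct, but the volume is $N^2N'$ instead of
$N'$. We remove the two extra factors with Lemma~\ref{le:shrink}. The
elements
\[
g=(1/N,\ tv^a),\qquad\chi=(-1/N,\ u^b)
\]
of $\Lambda(S^+)$ both have order $N$, since $N$ annihilates $\Lambda(S)$.
Modulo $R$,
\begin{align*}
\ip{\hat u^x}{g}_{S^+}&\equiv-tM[x,a]+tM[x,a]=0,\\
\ip{\chi}{\hat v^y}_{S^+}&\equiv-M[b,y]+M[b,y]=0,\\
\ip{\chi}{g}_{S^+}&\equiv-N'/N+tM[b,a]=-1\equiv0 .
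\end{align*}
Apply Lemma~\ref{le:shrink} to $S^+$ and $g$, obtaining a chain $S^\circ$
and programs $\Phi_1,\Psi_1$. All $\hat u^x$ and $\chi$ lie in $g^\perp$.
The element $\Psi_1\chi$ has order $N$ by part (c), and it is orthogonal to
every $\Phi_1\hat v^y$ by part (d). Apply the lemma again, to $S^\circ$ and
$\Psi_1\chi$, obtaining $S'$ and $\Phi_2,\Psi_2$. Then $\vol(S')=N'$. Since
the pairing is symmetric, $\Pi_{\rm row}=\Phi_2\circ\Psi_1$ and
$\Pi_{\rm col}=\Psi_2\circ\Phi_1$ have the required properties.
\end{proof}

The \emph{record} of the update consists of $a,b,t,N',S,S',u^b,v^a$ and the
two programs. It has size $\Ot(L)$. Given the record and $u^x$, we find the
new label of row $x$ in $\Ot(L)$ time: we read $M[x,a]$ from
$\ip{u^x}{v^a}_S$, form $\hat u^x$, and run $\Pi_{\rm row}$. We call this
\emph{replaying} the record. Columns are handled in the same way.

\subsection{Replaying Many Updates on All Labels}\label{se:batch}

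In this section we prove the following.

\begin{lemma}\label{le:batch}
Let $1\le d\le n$. Given a labeling and the records of the next $d$
updates, the result of replaying them on all labels can be computed in
$\Ot(T)$ time, where
\[
T=d^2L+\MM(n,d,d)\cdot L/d .
\]
\end{lemma}

We treat the rows. The argument for columns is the transposed one, with the
factor $-t$ in~(\ref{eq:plus}) replaced by $1$. Note that $T\ge nL$.

Let $B_0,\dots,B_d$ be the successive matrices, with inverses $M_\tau$ and
determinants $N_\tau$. Update $\tau$ adds $t_\tau$ to entry
$(a_\tau,b_\tau)$. The symbols $s_i$, $u^x$ and $v^y$ refer to the labeling
of $B_0$, and $k\le L$ is its number of non-unit moduli.

We give the registers fixed addresses. At the start of the replay of row
$x$, register $i\ge1$ holds $u^x_i$. Update $\tau$ creates register
$1-\tau$, with content
\begin{equation}\label{eq:create}
-t_\tau\,m_{x,\tau}/N_\tau,\qquad\text{where }m_{x,\tau}=M_{\tau-1}[x,a_\tau],
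\end{equation}
and then runs a local program that does not depend on $x$. By
Lemma~\ref{le:step}, the modulus at a given address is only ever replaced
by a divisor. By safety, \emph{the content of register $i\ge1$ is
annihilated by $s_i$ throughout the replay}.

All our matrix products have the following shape. For $r\ge d$, an
$n\times O(r)$ matrix is multiplied by an $O(r)\times O(d)$ matrix, both
with $\lambda$-digit entries. Cutting them into blocks, this takes time
\begin{equation}\label{eq:product}
\Ot\bigl(\MM(n,d,d)\cdot r\lambda/d\bigr).
\end{equation}

Let $h=\lceil L/d\rceil\ge3(\ell+\log n)$. To \emph{approximate} an element
of $Q$, or some representative of a class in $Q/R$, means to compute it in
fixed point with $O(h)$ digits and error at most $2^{-Ch}$. Here $C$ is any
constant chosen in advance. Since $d,|t_\tau|\le2^h$, a sum of $O(d)$
products of factors bounded by $2^{O(h)}$ can be approximated from
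approximations of the factors with a larger constant. Each quantity below
passes through only a constant number of such sums.

\subsubsection*{Approximating Linear Forms}

\begin{lemma}\label{le:forms}
Given $O(d)$ vectors $\kappa\in R^k$ with $|\kappa_i|\le|s_i|$, we can
approximate $\sum_i\kappa_iu^x_i\in Q/R$ for all of them and all $x$ in
$\Ot(T)$ time.
\end{lemma}

\begin{proof}
First consider the terms with $i\le d$. Write $u^x_i=U_{x,i}/s_i$ with
$|U_{x,i}|<|s_i|$, and split $U_{x,i}=\sum_jU_{x,i,j}\beta^{jh}$ into
pieces of $h$ digits. The number of pairs $(i,j)$ is at most $d+L/h\le2d$.
Since $U_{x,i,j}\in R$,
\[
\sum_{i\le d}\kappa_iu^x_i\equiv\sum_{i,j}U_{x,i,j}\,\theta_{i,j}\pmod R,
\]
where $\theta_{i,j}$ is the remainder of $\kappa_i\beta^{jh}/s_i$ after
rounding. Over all $\kappa$ there are $O(d^2)$ such remainders, and we
approximate each in $\Ot(L)$ time. One product~(\ref{eq:product}) with
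$r=d$ and $\lambda=O(h)$ then approximates all the sums.

Split the other indices into ranges $(c,2c]$, for $c=d,2d,4d,\dots$ less
than $k$. In such a range all $u^x_i$ have denominator $s_c$.
By~(\ref{eq:decay}), their numerators and the $\kappa_i$ have $O(L/c)$
digits. One product~(\ref{eq:product}) with $r=c$ and $\lambda=O(L/c)$
gives the exact sums over the range in $\Ot(T)$ time. We convert these
$O(nd)$ fractions to fixed point in $\Ot(h)$ time each, and add the
contributions of the $O(\log L)$ ranges.
\end{proof}

\begin{lemma}\label{le:pivots}
We can approximate $m_{x,\tau}\in Q$ for all $x$ and $\tau$ in $\Ot(T)$
time.
\end{lemma}

\begin{proof}
We have $M_0[x,a_\tau]\equiv\sum_i(s_iv^{a_\tau}_i)\,u^x_i$, where
representatives are chosen so that $s_iv_i^{a_\tau}\in R$ is reduced modulo
$s_i$. Lemma~\ref{le:forms} approximates these classes, and hence the small
elements $M_0[x,a_\tau]$ themselves. The identity
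$M_{\tau-1}=M_0-M_0(B_{\tau-1}-B_0)M_{\tau-1}$ gives
\[
m_{x,\tau}=M_0[x,a_\tau]-\sum_{\sigma<\tau}M_0[x,a_\sigma]\cdot t_\sigma\,m_{b_\sigma,\tau}.
\]
We find all $m_{b_\sigma,\tau}$ exactly by replaying the records on the $d$
rows $b_\sigma$, in $\Ot(d^2L)$ time. These values are small, so one
product~(\ref{eq:product}) with $r=d$ and $\lambda=O(h)$ finishes the
computation.
\end{proof}

A \emph{probe} consists of an instant of the replay, a register $i$, and a
multiplier $\mu\in R$ with $O(L)$ digits. Its value on row $x$ is
$\mu w_i\in Q/R$, where $w_i$ is the content of the register at that
instant of the replay of row $x$.

\begin{lemma}\label{le:probes}
We can approximate the values of $O(d)$ probes on all rows in $\Ot(T)$
time.
\end{lemma}

\begin{proof}
We show how to compute for one probe, in $\Ot(dL)$ time, coefficients
$\kappa_i\in R$ and $\eta_\tau\in Q$ such that its value on every row $x$
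is
\begin{equation}\label{eq:probe}
\sum_{i=1}^k\kappa_iu^x_i+\sum_{\tau=1}^d\eta_\tau m_{x,\tau}\pmod R,
\qquad|\kappa_i|\le|s_i|,\quad|\eta_\tau|\le1/2 .
\end{equation}
This suffices. The first sum is handled by Lemma~\ref{le:forms}. Since the
$\eta_\tau$ are bounded, the second is handled by Lemma~\ref{le:pivots} and
one more product with $r=d$ and $\lambda=O(h)$.

We go backwards through the replay from the instant of the probe. We keep
an expression $\sum_i\kappa_iw_i+\sum_\tau\eta_\tau m_{x,\tau}$ for its
value in terms of the register contents at the current instant, valid for
every $x$. Initially the expression is $\mu w_i$. While we are inside an
update, we reduce each $\kappa_i$ modulo the corresponding modulus of that
update's chain $S^+$. Safety ensures that this does not change the value.

To pass an instruction $w_i\leftarrow cw_i+c'w_j$, we replace
$(\kappa_i,\kappa_j)$ by $(c\kappa_i,\ \kappa_j+c'\kappa_i)$. A whole local
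program is passed in $\Ot(L)$ time.

It remains to pass the creation of register $1-\tau$.
By~(\ref{eq:create}), its term is $\xi\,m_{x,\tau}$ with
$\xi=-\kappa_{1-\tau}t_\tau/N_\tau$. This coefficient may be huge, so we
round it: $\xi=\nu+\eta_\tau$, with $\nu\in R$ and $|\eta_\tau|\le1/2$. We
keep the term $\eta_\tau m_{x,\tau}$ and move the rest back onto the
registers, as follows. At this instant the other registers hold the label
of row $x$ for $B_{\tau-1}$. Let $\tilde s_i$ be their moduli, and let
$\tilde v$ be the label of column $a_\tau$ stored in the record. Since
$\nu\in R$,
\[
\nu\,m_{x,\tau}\equiv\sum_i(\nu\,\tilde s_i\tilde v_i)\,w_i\pmod R .
\]
So we add $\nu\tilde s_i\tilde v_i\in R$ to each $\kappa_i$, modulo
$\tilde s_i$. We find the residues of $\nu$ by reducing it successively
along the chain. This step also takes $\Ot(L)$ time. After at most $d$
updates we reach the start of the replay and obtain~(\ref{eq:probe}).
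\end{proof}

\subsubsection*{Recovering the Labels Exactly}

\begin{lemma}\label{le:head}
We can compute the exact final contents of the registers $1-d,\dots,d$, for
all rows, in $\Ot(T)$ time.
\end{lemma}

\begin{proof}
For such a register, let $s$ be its final modulus and let
$J=\lfloor(\log|s|)/h\rfloor$. We probe it at the end of the replay with
the multipliers $\beta^{jh}$, $0\le j\le J$. The final moduli form a chain,
so there are at most $2d+L/h\le3d$ probes in all, and
Lemma~\ref{le:probes} applies.

Fix a row and a register, with final content $w$. We now have values
$\tilde\xi_j$ within $2^{-3h}$ of representatives $\xi_j$ of $\beta^{jh}w$.
The element $\alpha_j=\beta^h\xi_j-\xi_{j+1}$ lies in $R$, so we obtain it
by rounding $\beta^h\tilde\xi_j-\tilde\xi_{j+1}$. Then
\[
\xi_0=\sum_{j<J}\alpha_j\beta^{-(j+1)h}+\beta^{-Jh}\xi_J .
\]
Using $\tilde\xi_J$ in place of $\xi_J$ gives $\xi_0$ with error at most
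$2^{-(J+3)h}$. Since $s\xi_0\in R$ and $|s|<2^{(J+1)h}$, multiplying by $s$
and rounding gives $s\xi_0$ exactly. This takes $\Ot((J+1)h)$ time, which
sums to $\Ot(nL)$ over all rows and registers.
\end{proof}

\begin{lemma}\label{le:tail}
We can compute the exact final contents of the registers $i>d$, for all
rows, in $\Ot(T)$ time.
\end{lemma}

\begin{proof}
Registers beyond $k$ always hold zero. Define the \emph{history} of a
register as the list of its successive contents during the replay of a row.
Each update writes it $O(1)$ times, so a history has length $O(d)$.

Fix $c\in\{d,2d,4d,\dots\}$ with $c<k$, and consider the registers in
$[c,2c]$. All their contents are annihilated by $s_c$, and
$|s_c|\le2^{L/c}\le2^h$. Lemma~\ref{le:probes} with $\mu=1$, followed by
multiplication by $s_c$ and rounding, gives the exact histories of
registers $c$ and $2c$ for all rows. From now on we multiply all contents
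by $s_c$ and compute exactly in $R/(s_c)$, with elements of $O(L/c)$
digits.

Suppose we know the histories of the two endpoints of an interval
$[p,p+r]\subseteq[c,2c]$, where $r\ge d$. An instruction that writes an
interior register reads only registers of the interval. So every content of
an interior register is a linear form over $R/(s_c)$ in $O(r)$ known
values, namely the initial contents of the interior and the two histories.
The form does not depend on the row. We find its coefficients by going
backwards through the $O(dr)$ instructions that write the interior,
treating each read of an endpoint as an input. This takes
$\Ot(drL/c)$ time per form. By~(\ref{eq:product}), any $O(d)$ such contents
can therefore be computed for all rows in time
\[
\Ot\Bigl(d^2r\cdot\frac Lc+\MM(n,d,d)\cdot\frac rd\cdot\frac Lc\Bigr)
=\Ot\Bigl(T\cdot\frac rc\Bigr).
\]
We start from $[c,2c]$. If $r>d$, we compute the history of the midpoint
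and recurse on both halves. If $r=d$, we compute the final contents of the
$d-1$ interior registers. Each level of the recursion has $c/r$ intervals,
and so costs $\Ot(T)$. There are $O(\log L)$ levels and $O(\log L)$ values
of $c$.
\end{proof}

Lemmas~\ref{le:head} and~\ref{le:tail} together prove
Lemma~\ref{le:batch}.

\section{Deterministic Transitive Closure in $O(n^{1.536})$ Time}\label{se:main}

We now solve the problem of Definition~\ref{def:inverse} and apply the
solution to graphs.

\subsection{Data Structure}

Fix $1\le d\le n$, and divide the updates into phases of $d$ updates each.

\begin{datastructure}
We maintain:
\begin{enumerate}
\item the current chain $S$ and the current determinant $N$;
\item a {\sc Base} labeling, of the matrix as it was at the start of the
previous phase (during the first phase, of the initial matrix);
\item a {\sc Log} with the records of the at most $2d$ updates since then;
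\item a {\sc Rebuild} in progress, which applies Lemma~\ref{le:batch} to
the base and the $d$ records of the previous phase (none during the first
phase).
\end{enumerate}
\end{datastructure}

\subsection{Implementation of Operations}

\op{Init$(q)$}
Let $S$ consist of $n$ copies of $q$, and let $N=q^n$. Let both $u^x$ and
$v^x$ have $1/q$ in position $x$ and zero elsewhere. This is a labeling of
$qI$. The log is empty.

\op{Lookup$(x,y)$}
Replay the log on copies of the base labels of row $x$ and column $y$. Pair
the results, and return the small representative.

\op{Update$(a,b,t)$}
\vspace{-6mm}
\begin{enumerate}
\item Replay the log on copies of the base labels of row $b$ and column $a$.
\item Compute the record of the update by Lemma~\ref{le:step}, append it to
the log, and replace $S,N$ by $S',N'$.
\item Perform a $1/d$ fraction of the work of the rebuild, if there is one.
\item If a phase ends, make the output of the finished rebuild, if any, the
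new base, and drop the $d$ records that it used. Then start a rebuild on
the $d$ records of the phase just ended.
\item Return $N$ and $S$.
\end{enumerate}

\subsection{Analysis}

\begin{theorem}\label{th:main}
Over $\Z$ or $\F[z]$, and for any $1\le d\le n$, the exact dynamic inverse
problem has a deterministic solution with worst-case times $\Ot(\ell n^2)$
for {\tt Init}, $\Ot(\ell nd)$ for {\tt Lookup}, and
\[
\Ot\bigl(\ell\cdot(nd+\MM(n,d,d)\cdot n/d^2)\bigr)
\]
for {\tt Update}. For a suitable $d$, both {\tt Update} and {\tt Lookup}
take $O(\ell n^{1.536})$ time.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:step} and induction, replaying the log on the base gives a
labeling of the current matrix. Step~4 does not change this labeling,
because a rebuild outputs exactly the labels that replaying would produce.
So {\tt Lookup} is correct, and by Lemma~\ref{le:smith} so is
{\tt Update}.

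Replaying the log on one label takes $\Ot(dL)$ time, a new record takes
$\Ot(L)$, and step~3 takes $\Ot(T/d)$. Since $L=\Ot(\ell n)$, this gives
the stated bounds. For $d=\lceil n^\delta\rceil$,
inequality~(\ref{eq:omega}) bounds the exponent of $n$ in the update time
by
\[
\max\{1+\delta,\ 2-\delta+\delta^2/4\},
\]
up to an arbitrarily small constant. At $\delta=4-2\sqrt3$ both terms equal
$5-2\sqrt3<1.536$.
\end{proof}

Integer matrices whose entries and inverses are polynomially bounded become
admissible, with $\ell=O(\log n)$, after multiplication by a fixed integer.
One may also start from any admissible integer matrix after polynomial-time
preprocessing. Indeed, if $UBV=\mathrm{diag}(s_1,\dots,s_n)$ is a Smith
form with unimodular multipliers (see~\cite{St00}), ordered as a chain,
then $u^x_i=V[x,i]/s_i$ and $v^y_i=U[i,y]/s_i$ define a labeling.

\begin{theorem}\label{th:tc}
Fully dynamic transitive closure on general directed graphs can be solved
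deterministically with $\Ot(n^2)$ initialization time and $O(n^{1.536})$
worst-case time per {\tt Insert}, {\tt Delete} and {\tt Query}. After each
update the algorithm also reports whether the graph is acyclic. For
$1/n\le\epsilon\le1$, queries can return a $(1+\epsilon)$-approximation of
the distance, with $O(n^{1.536}/\epsilon)$ time per operation.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:main} over $\Z$ to $B=qI-A$ with $q=4n$. By
Lemma~\ref{le:reduction}, $B$ is always admissible with $\ell=O(\log n)$,
and $x$ reaches $y$ if and only if {\tt Lookup}$(x,y)\ne0$. An edge update
changes one entry of $B$. Moreover,
\[
\det B=q^n\exp\Bigl(-\sum_{j\ge1}\frac{\mathrm{tr}(A^j)}{j\,q^j}\Bigr),
\]
so $\det B=q^n$ if and only if $G$ has no cycle.

For distances take $q=n^{r+1}$ with $r=\lceil2/\epsilon\rceil$, so that
$q\ge4n$ and $\ell=O(\epsilon^{-1}\log n)$. Suppose that the distance from
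$x$ to $y$ is $k$, with $1\le k<n$. By binary search we find the largest
$j\le n$ with $M[x,y]\le2n^jq^{-j-1}$. Lemma~\ref{le:reduction} gives
$j\ge k$, and also $q^{-k}\le2(n/q)^j$. The latter implies
$jr\le k(r+1)+1$, and so $j\le(1+2/r)k\le(1+\epsilon)k$.
\end{proof}

These bounds count bit operations, so they hold on a RAM with words of
$O(\log n)$ bits.

\section{Further Applications}\label{se:more}

We now apply Theorem~\ref{th:main} over polynomials.

\begin{theorem}\label{th:charpoly}
Let $\F$ be any field. The characteristic polynomial and the Frobenius
normal form of a matrix $A\in\F^{n\times n}$ can be maintained
deterministically under arbitrary entry updates with $O(n^{1.536})$ field
operations per update in the worst case, after polynomial preprocessing.
\end{theorem}

\begin{proof}
The matrix $B=zI-A$ is always admissible with $\ell=1$, since its
determinant has degree $n$ and its cofactors have smaller degree. Its
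determinant is the characteristic polynomial of $A$. Its invariant factors,
made monic, specify the companion blocks of the Frobenius form. We start
from {\tt Init}$(z)$ and insert the initial entries one by one.
\end{proof}

For weighted graphs we use the standard encodings of weights as exponents,
for paths~\cite{S05} and for matchings~\cite{T47,L79}. Only these
encodings are randomized.

\begin{theorem}\label{th:weighted}
Let $1\le W\le n^{O(1)}$. The following can be done in $O(Wn^{1.536})$
worst-case time per edge update or query, correctly with high probability
over any fixed sequence of polynomially many operations:
\begin{enumerate}
\item[(a)] in a digraph with weights in $\{-W,\dots,W\}$, detect negative
cycles and, when there is none, answer exact distance queries;
\item[(b)] in an undirected graph with weights in $\{1,\dots,W\}$, report
the maximum weight of a matching.
\end{enumerate}
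\end{theorem}

\begin{proof}
Let $C(X)$ be a polynomial matrix of degree at most $D\ge1$ such that
$C(1)$ is nonsingular. Then $B(z)=z^DC(1+1/z)$ has degree $D$ and leading
coefficient $C(1)$, so it is admissible with $\ell=D$. The substitution
$z=1/(X-1)$ recovers $\det C$ and entries of $C^{-1}$ from those for $B$ in
$\Ot(nD)$ time. Below, $\F$ is a prime field of sufficiently large
polynomial size, and each inserted edge $e$ of weight $w_e$ receives a
fresh random $r_e\in\F$. All polynomials in the $r_e$ that we consider have
degree $O(n)$. By the Schwartz--Zippel lemma, the nonzero ones evaluate to
nonzero values with high probability.

(a) Let $A(X)$ have entries $r_eX^{w_e}$, and take $C=X^W(I-A)$ and $D=2W$.
The determinant of $I-A$ is a signed sum over sets of disjoint cycles.
Entry $(x,y)$ of its adjugate is a signed sum over simple paths from $x$ to
$y$, each together with a set of cycles disjoint from it and from each
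other. Different terms have different monomials in the $r_e$. So the
determinant contains a negative power of $X$ exactly when there is a
negative cycle. If there is none, the lowest power in the adjugate entry is
the distance.

(b) Take two copies of the graph, and join the two copies of each vertex by
an edge of weight $0$ with $r_e=1$. The other edges receive independent
values. Let $C$ be the skew-symmetric Tutte matrix, with entries
$\pm r_eX^{w_e}$, and let $D=W$. A heaviest perfect matching of the doubled
graph has twice the desired weight. Different perfect matchings give
different monomials in the Pfaffian, whose square is $\det C$. So
$\deg\det C$ is four times the desired weight. An edge update changes four
entries. We apply a fixed signed permutation of the rows that makes $C=I$
for the empty graph.

In both cases the initial $B$ has the form $qI$. After each entry update,
$\det C(1)$ is a polynomial in the random values with constant term $1$, so
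$C(1)$ is nonsingular with high probability. Theorem~\ref{th:main} now
applies.
\end{proof}

For comparison, the distance bound of~\cite{BKP26} is for positive weights,
and is obtained by replacing $n$ with $Wn$.

\section{Conclusions}\label{se:concl}

We have shown that the weighted path counts of a digraph can be maintained
exactly, with all their digits, in $O(n^{1.536})$ time per operation. This
lowers the deterministic exponent of fully dynamic transitive closure from
$1.969$ to $1.536$. The same algorithm removes both the randomization and
the genericity assumption from subquadratic maintenance of the
characteristic polynomial.

Three questions remain open. First, randomized algorithms~\cite{BNS19} are
still polynomially faster, and we do not know whether this gap is
necessary. Second, our queries compute an $n$-bit number to decide a single
bit, so matching the sublinear query time of~\cite{DI} will need another
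idea. Third, over the integers we need a bound on the entries of the
inverse. Removing it would also give the unweighted number of paths between
two vertices of an acyclic graph.

\end{document}
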